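\documentclass[12pt]{amsart}
\usepackage[a4paper,textwidth=450pt,textheight=675pt]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Q{\mathbb Q}
\newcommand\g{\mathfrak g}
\newcommand\m{\mathfrak m}
\newcommand\D{\mathcal D}
\newcommand\ii{\sqrt{-1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\HT}{HT}

\title[Markman operators for derived equivalences]{Markman operators for derived equivalences of holomorphic symplectic varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

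\begin{abstract}
Markman's monodromy operators, which underlie Wang's proof of the Virasoro constraints for K3 surfaces, are isomorphisms between cohomology rings of moduli spaces of sheaves. Conjectures of Orlov and of Fu--Vial predict that any two derived equivalent hyperk\"ahler varieties are related by such an isomorphism, induced by an algebraic cycle. Maulik--Shen--Yin proved this for varieties of $K3^{[n]}$-type. We prove it for every projective holomorphic symplectic manifold: all its Fourier--Mukai partners are symplectic and have the same homological motive, as an algebra. In particular, the rational cohomology ring with its Hodge structure, and the Galois representation in each degree, are derived invariants.
\end{abstract}

\maketitle

\section{Introduction}

An isometry between the Mukai lattices of two K3 surfaces usually respects neither the degree nor the cup product. Markman \cite{Mar08} discovered that it nevertheless gives an isomorphism of graded rings on the cohomology of moduli spaces of sheaves. This operator leads to the universality of descendent integrals \cite{Obe} and to the Virasoro constraints for K3 surfaces \cite{Wang}. I first review this story. I then turn to the conjecture that operators of the same kind exist for all hyperk\"ahler varieties, where there is no surface and no universal sheaf to construct them from.

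\subsection{Markman's operator and Virasoro constraints for K3 surfaces}

For $i=1,2$, let $M_i$ be a smooth projective moduli space of stable sheaves with Mukai vector $v_i$ on a K3 surface $S_i$.

\begin{theorem}[Markman \cite{Mar08}]\label{markman}
An isometry $g$ of Mukai lattices with $g(v_1)=v_2$ induces an isomorphism of graded rings $\gamma(g):H^*(M_1,\Q)\to H^*(M_2,\Q)$ which preserves integrals and Chern classes.
\end{theorem}

If $g$ comes from an equivalence $D^b(S_1)\cong D^b(S_2)$, then $\gamma(g)$ is given by a Chern class of a relative Ext complex, so it is an algebraic correspondence.

The Virasoro constraints for moduli of sheaves \cite{Mor,vB,BLM} are identities of the form
\[
\int_M (R_k+T_k+S_k)D=0 .
\]
Here $D$ is a polynomial in descendents, $R_k$ is a derivation, $T_k$ is a multiplication operator, and $S_k$ is a correction related to the normalization of the universal sheaf. Wang \cite{Wang} proved them for K3 surfaces by moving the integrals to a Hilbert scheme of points with $\gamma(g)$.

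\subsection{Derived equivalences and the multiplicative Orlov conjecture}

Let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence between smooth projective varieties. It induces a linear isomorphism $\Phi^H:H^*(X,\Q)\to H^*(Y,\Q)$, which again mixes the degrees and is not multiplicative.

\begin{conjecture}\label{conj}
Let $X$ and $Y$ be derived equivalent smooth projective varieties.
\begin{enumerate}
\item[$\mathrm{(i)}$] \textup{(Orlov \cite{Orl})} The rational Chow motives of $X$ and $Y$ are isomorphic.
\item[$\mathrm{(ii)}$] \textup{(Fu--Vial \cite{FV})} If $X$ and $Y$ are hyperk\"ahler, the motives are isomorphic as algebra objects.
\end{enumerate}
\end{conjecture}

For K3 surfaces, part (i) is due to Huybrechts \cite{Huy18} and part (ii) to Fu and Vial \cite{FV}. In higher dimension, Huybrechts and Nieper-Wi\ss kirchen \cite{HNW} showed that a Fourier--Mukai partner of a hyperk\"ahler variety is hyperk\"ahler. Hochschild cohomology then gives an isomorphism of the complex cohomology rings, but it gives no control of the rational structures. Taelman \cite{Tae} proved that the Looijenga--Lunts--Verbitsky (LLV) algebra is a derived invariant. He deduced that the rational Hodge structures $H^i(X,\Q)$ and $H^i(Y,\Q)$ of derived equivalent hyperk\"ahler varieties are isomorphic for each $i$.

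For homological motives, Conjecture \ref{conj}(ii) asks for a graded ring isomorphism $H^*(X,\Q)\to H^*(Y,\Q)$ which, together with its inverse, is induced by an algebraic cycle. In other words, it asks for a Markman operator. The closest earlier result uses the hyperholomorphic bundles of \cite{Mar24}.

\begin{theorem}[Maulik--Shen--Yin \cite{MSY}]
Derived equivalent hyperk\"ahler varieties of $K3^{[n]}$-type have isomorphic homological motives, compatibly with the cup product.
\end{theorem}

In Theorem \ref{main}, both parts of Conjecture \ref{conj} are proven for homological motives whenever $X$ carries a holomorphic symplectic form, with no assumption on $Y$. This covers hyperk\"ahler varieties of every deformation type, known or not. It also covers their products with each other and with even-dimensional abelian varieties, and the symplectic \'etale quotients of these products. For Chow motives I obtain part (i) when the motive of $X$ is finite-dimensional. The conjecture for Chow motives is not proven here in general.

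The idea is to correct $\Phi^H$ by an element of the LLV group, and there are two main points. The first is that \emph{any} such correction which preserves degrees is a scalar multiple of a ring isomorphism. The reason is that the algebra of cup products and the algebra of Hochschild operators are conjugate under the complex LLV group, while the degree zero part of that group normalizes the cup products. The second point is that a correction can always be built from $\Phi^H$, its inverse, and divisors on $X$ and $Y$. The dual Lefschetz operators occur in the argument but not in the resulting cycle, so no standard conjecture is needed.

The comparison of the two algebras goes back to Verbitsky \cite{Ver99}, and it is the basis of \cite{Tae}. Corrections of $\Phi^H$ by the LLV group appear in \cite{Tae,Mar24,MSY}. The structure of the LLV algebra, in the generality needed here, is derived from identities having the shape of Virasoro constraints. The logic of \cite{Wang} is thus reversed: the constraints come first, and the Markman operator is deduced from them.

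Section \ref{sec:operators} fixes the notation and states the main theorem. Section \ref{sec:vir} proves the Virasoro-type constraints. Section \ref{sec:tools} collects what is needed from Hochschild cohomology and Hodge theory. Section \ref{sec:proof} constructs the Markman operator. Section \ref{sec:app} treats Chow motives, fields of definition and canonical covers.

\section{Markman operators}\label{sec:operators}

Unless stated otherwise, varieties are smooth, connected and projective over $\C$, and equivalences are exact and $\C$-linear. A variety is \emph{symplectic} if it has an everywhere nondegenerate holomorphic $2$-form. It is \emph{hyperk\"ahler} if it is also simply connected and $h^{2,0}=1$.

Let $Z$ be a variety of dimension $d$, and put $H(Z)=H^*(Z,\Q)$. Subscripts $\R$ and $\C$ denote extension of scalars. Write $L_x$ for cup product with $x$, and put
\[
A(Z)=\{L_x : x\in H(Z)_\C\}\subset \End H(Z)_\C .
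\]
Define operators $h$, $W$ and $C$ by
\[
h=p+q-d,\qquad W=q-p,\qquad C=\ii^{\,p-q}\qquad\text{on } H^{p,q}(Z).
\]
The operator $h$ is rational, $C$ is real, and $\overline W=-W$. Define a nondegenerate bilinear form by
\[
\phi(a,b)=(-1)^{i(i-1)/2}\int_Z ab,\qquad a\in H^i(Z,\Q).
\]
An operator $T$ is \emph{$\phi$-skew} if $\phi(Ta,b)+\phi(a,Tb)=0$ for all $a,b$. The operator $h$ is $\phi$-skew, and so is $L_\eta$ for $\eta\in H^2$.

A class $\eta\in H^2(Z,\C)$ is a \emph{Lefschetz class} if $L_\eta^k:H^{d-k}\to H^{d+k}$ is bijective for all $k\geq0$. Equivalently, there is an operator $\Lambda_\eta$ such that $(L_\eta,h,\Lambda_\eta)$ is an $\mathfrak{sl}_2$-triple. The third member of a triple is determined by the first two. It follows that $\Lambda_\eta$ is $\phi$-skew. It also follows, by Cramer's rule, that $\eta\mapsto\Lambda_\eta$ is a regular map on the Zariski open set of Lefschetz classes.

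The \emph{LLV algebra} $\g(Z)\subset\End H(Z)$ is the Lie algebra generated by $L_\eta$ and $\Lambda_\eta$ for all rational Lefschetz classes \cite{LL,Ver96}. By Zariski density, $\g(Z)_\C$ contains the triples of all complex Lefschetz classes. A Lie algebra generated by $\mathfrak{sl}_2$-triples is perfect, hence algebraic. The \emph{LLV group} $G(Z)\subset \mathrm{GL}(H(Z))$ is the connected $\Q$-subgroup with Lie algebra $\g(Z)$. It preserves $\phi$.

A linear map $H(Z)\to H(Z')$ is \emph{algebraic} if it is induced by a cycle with rational coefficients on $Z\times Z'$, not necessarily of pure dimension. For an equivalence $\Phi:D^b(X)\to D^b(Y)$ with kernel $\mathcal E$, the map $\Phi^H$ is induced by $\operatorname{ch}(\mathcal E)\sqrt{\operatorname{td}_{X\times Y}}$. Suppose that $K_X$ is trivial. The following facts are in \cite[Chapters 4 and 5]{Huy06}.
\begin{itemize}
\item $\dim Y=\dim X$, and $K_Y$ is trivial.
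\item $\Phi^H$ is invertible, and its inverse is algebraic.
\item $\Phi^H$ commutes with $W$ and preserves $\phi$.
\end{itemize}
For the last item, note that $\Phi^H$ preserves the parity of degrees and the Mukai pairing, and that the Mukai pairing is $\phi$ on even classes and $\ii\,\phi$ on odd classes.

Here is the main result.

\begin{theorem}\label{main}
Let $X$ be a symplectic variety, let $Y$ be any variety, and let $\Phi:D^b(X)\to D^b(Y)$ be an equivalence. Then $Y$ is symplectic, and there are $g\in G(X)(\Q)$ and $r\in\Q^\times$ such that
\[
\gamma=r^{-1}\,\Phi^H\circ g:\ H^*(X,\Q)\longrightarrow H^*(Y,\Q)
\]
has the following properties.
\begin{enumerate}
\item[$\mathrm{(i)}$] $\gamma$ is an isomorphism of graded rings.
\item[$\mathrm{(ii)}$] $\gamma$ and $\gamma^{-1}$ are induced by algebraic cycles with rational coefficients, of pure dimension $\dim X$.
\item[$\mathrm{(iii)}$] $\int_Y\gamma(x)=r^{-2}\int_X x$ for all $x\in H^*(X,\Q)$.
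\end{enumerate}
In particular, the homological motives of $X$ and $Y$ are isomorphic as algebra objects, and $\gamma$ is an isomorphism of Hodge structures in each degree.
\end{theorem}

\begin{remark}
I call $\gamma$ a \emph{Markman operator} for $\Phi$. It is not unique. In contrast with Theorem \ref{markman}, I do not claim that it preserves Chern classes, or that $r^2=1$ can be arranged.
\end{remark}

\section{Virasoro-type constraints}\label{sec:vir}

Let $X$ be a symplectic variety of dimension $2n$. Put $H=H(X)$, $A=A(X)$, $\g=\g(X)$ and $G=G(X)$.

By Yau's theorem, $X$ has a hyperk\"ahler metric \cite{Bea}. Let $\omega_1,\omega_2,\omega_3$ be its K\"ahler forms, with $\omega_1$ belonging to the given complex structure. Then $\sigma=\omega_2+\ii\,\omega_3$ is a holomorphic symplectic form. The pointwise adjoint $\Lambda_j$ of $\omega_j\wedge$ preserves harmonic forms, and it acts on them as $\Lambda_{[\omega_j]}$.

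The pointwise adjoint of $\sigma\wedge$ is $\Lambda_2-\ii\,\Lambda_3$. At each point there is a unitary coframe in which $\sigma$ is a fixed multiple of $\sum_j\xi_{2j-1}\wedge\xi_{2j}$. In this coframe one sees that the adjoint is a constant multiple of the contraction with the holomorphic bivector $\sigma^{-1}$. Let $\iota$ be the multiple of it for which
\begin{equation}\label{iota}
[\sigma\wedge,\iota]=p-n\qquad\text{on forms of type }(p,q).
\end{equation}
The operator $\iota$ commutes with $\bar\partial$ and preserves harmonic forms. Its action on cohomology, also written $\iota$, lies in $\g_\C$.

Fix a Lefschetz class $\eta$. For homogeneous $x\in H_\C$, define two operators on $H_\C$ by
\[
R_x(D)=\Lambda_\eta(xD)-\Lambda_\eta(x)\,D-x\,\Lambda_\eta(D),\qquad T_x(D)=2\Lambda_\eta(x)\,D .
\]

\begin{theorem}\label{vir}
For every Lefschetz class $\eta$ and every homogeneous $x$, the operator $R_x$ is a graded derivation of $H^*(X,\C)$, and
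\[
\int_X(R_x+T_x)D=0\qquad\text{for all }D\in H^*(X,\C).
\]
\end{theorem}

For $x=\eta$ this is the dimension constraint, which is the case $k=0$ of the Virasoro constraints. The content of the theorem is that $R_x$ is a derivation. I use the name Virasoro only for the shape of the identity; no comparison with the operators of \cite{Wang} is needed below.

The proof uses the order of an operator on a graded commutative algebra, as in Koszul's work on Poisson manifolds \cite{Kos}. Put $\D^s=0$ for $s<0$, and
\[
\D^s=\{T\in\End H_\C : [T,L_x]\in\D^{s-1}\text{ for all }x\}\qquad(s\geq0),
\]
where the brackets are supercommutators. Then $\D^0=A$. An operator $T$ lies in $\D^1$ if and only if $T-L_{T(1)}$ is a derivation. The Jacobi identity and induction give
\begin{equation}\label{order}
[\D^s,\D^t]\subset\D^{s+t-1}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{vir}]
The image of $\Lambda_\eta$ has no component in top degree, so $\int_X\Lambda_\eta(xD)=0$. Since $\Lambda_\eta$ is $\phi$-skew, $\int_X x\,\Lambda_\eta(D)=\int_X\Lambda_\eta(x)\,D$. These two facts give the integral identity. It remains to show that $\Lambda_\eta\in\D^2$.

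On differential forms, $\iota$ is a sum of products of two contractions with vector fields. Its triple supercommutator with any three wedge products therefore vanishes. The same holds on Dolbeault cohomology, which Hodge theory identifies with $H_\C$ as a ring. Hence $\iota\in\D^2$. Complex conjugation preserves $\D^2$, so $\Lambda_{\eta_0}\in\D^2$ for $\eta_0=[\omega_2]$.

For $\xi\in H^2(X,\C)$, the operator $[L_\xi,\Lambda_{\eta_0}]$ has degree $0$ and lies in $\D^1$. After subtracting a scalar it becomes a derivation $\partial_\xi$, which depends linearly on $\xi$. We have
\[
L_{\partial_\xi\eta_0}=[[L_\xi,\Lambda_{\eta_0}],L_{\eta_0}]=[L_\xi,-h]=2L_\xi ,
\]
so $\partial_\xi\eta_0=2\xi$. Thus the map $\xi\mapsto\exp(\partial_\xi)\eta_0$ has invertible differential at $0$, and its image contains a neighbourhood of $\eta_0$.

Each $a=\exp(\partial_\xi)$ is an automorphism of the graded ring $H_\C$. Hence $\Lambda_{a\eta_0}=a\Lambda_{\eta_0}a^{-1}$ lies in $\D^2$. The regular map $\eta\mapsto\Lambda_\eta$ therefore takes values in the linear space $\D^2$ on a Zariski dense set, and so everywhere.
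\end{proof}

For hyperk\"ahler manifolds and for tori, the next proposition follows from \cite{LL,Ver96}. Theorem \ref{vir} gives it for all symplectic varieties at once. Let $\g_j$ be the eigenspace of $\ad h$ on $\g$ with eigenvalue $j$.

\begin{proposition}\label{structure}
We have
\[
\g=\g_{-2}\oplus\g_0\oplus\g_2,\qquad \g_2=\{L_\xi:\xi\in H^2(X,\Q)\},\qquad \g_0=[\g_2,\g_{-2}].
\]
Every element of $G(\C)$ which commutes with $h$ normalizes $A$.
\end{proposition}

\begin{proof}
By \eqref{order}, the operators of degree $2j$ in $\D^{1-j}$, for $j\in\mathbb Z$, span a Lie algebra. It contains the generators of $\g$ by Theorem \ref{vir}. Hence $\g_{2j}\subset\D^{1-j}$.

This shows that $\g_{2j}=0$ for $j\geq2$. By $\mathfrak{sl}_2$-theory the same holds for $j\leq-2$. It also shows that $\g_2$ consists of cup products, and all classes of degree $2$ occur because the Lefschetz classes span. The subspace $\g_{-2}+[\g_2,\g_{-2}]+\g_2$ is a subalgebra containing the generators, so it equals $\g$.

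The centralizer of $h$ in $G$ is the centralizer of the torus $\{t^h\}$, so it is connected \cite[11.12]{Bor}. Its Lie algebra is $\g_0\subset\D^1$, and $[\D^1,A]\subset A$. It therefore normalizes $A$.
\end{proof}

\section{Hochschild cohomology and the Hodge--Riemann relations}\label{sec:tools}

For a variety $Z$, the ring $\HT^*(Z)=\bigoplus_{i,j}H^j(Z,\bigwedge^iT_Z)$, graded by $i+j$, acts on
\[
H(Z)_\C=\bigoplus_{p,q}H^q(Z,\Omega^p_Z)
\]
by contraction. Let $B(Z)\subset\End H(Z)_\C$ be its image. A class in $H^j(Z,\bigwedge^iT_Z)$ maps $H^{p,q}$ to $H^{p-i,q+j}$. Its operator therefore has eigenvalue $i+j$ for $\ad W$, and eigenvalue $j-i$ for $\ad h$.

\begin{theorem}[\cite{CRV,MS}; see {\cite[Section 2]{Tae}}]\label{hochschild}
For any equivalence $\Phi:D^b(Z)\to D^b(Z')$, one has
\[
\Phi^H\,B(Z)\,(\Phi^H)^{-1}=B(Z').
\]
\end{theorem}

Indeed, $\Phi$ induces isomorphisms on Hochschild cohomology and homology which respect the action of the first on the second. By Calaque--Rossi--Van den Bergh, the Hochschild--Kostant--Rosenberg isomorphisms, twisted by the square root of the Todd class, turn this action into contraction. By Macr\`i--Stellari, they turn the map on Hochschild homology into $\Phi^H$.

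For a subalgebra $\mathcal B\subset\End H(Z)_\C$ and an operator $k$, let $\mathfrak l(\mathcal B,k)$ be the Lie algebra generated by all $\mathfrak{sl}_2$-triples $(b,k,b')$ with $b\in\mathcal B$. Thus $\g(Z)_\C=\mathfrak l(A(Z),h)$. The following lemma is essentially in \cite{Ver99} and \cite[Section 2]{Tae}. I include the proof because it will be used for the whole algebra $A(X)$, and not only in degree $2$.

\begin{lemma}\label{rotation}
Let $X$ be a symplectic variety. There is $\rho\in G(X)(\C)$ such that
\[
\rho\, h\,\rho^{-1}=W,\qquad \rho\,A(X)\,\rho^{-1}=B(X).
\]
Consequently $W\in\g(X)_\C$ and $\g(X)_\C=\mathfrak l(B(X),W)$.
\end{lemma}

\begin{proof}
Take $\rho=\exp(L_\sigma)\exp(-\iota)\exp(L_\sigma)$, the Weyl element of the triple \eqref{iota}. It lies in $G(X)(\C)$. It changes the sign of the operator $p-n$ and commutes with $q-n$, so it conjugates $h$ to $W$.

The same formula defines $\rho$ on differential forms, where it commutes with $\bar\partial$ and with wedging by $(0,1)$-forms. Let $\xi$ be a local $(1,0)$-form. Then $[\sigma\wedge,\xi\wedge]=0$, and $[\iota,\xi\wedge]$ is the contraction with a vector field $\xi^\sharp$. The map $\xi\mapsto\xi^\sharp$ is a holomorphic isomorphism $\Omega_X\to T_X$. The operators $\xi\wedge$ and $[\iota,\xi\wedge]$ span a standard representation of $\mathfrak{sl}_2$. Hence $\rho(\xi\wedge)\rho^{-1}$ is the contraction with $-\xi^\sharp$.

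It follows that $\rho$ conjugates wedging by a form with values in $\Omega^p_X$ to contraction by the corresponding form with values in $\bigwedge^pT_X$. Passing to Dolbeault cohomology gives $\rho A(X)\rho^{-1}=B(X)$. Finally, $\rho$ normalizes $\g(X)_\C$, which gives the last assertions.
\end{proof}

The other tool is a standard form of the Hodge--Riemann relations; compare \cite[Section 1]{LL}. Let $Z$ be any variety with an ample class $\omega$. Put $e=L_\omega$, $f=\Lambda_\omega$ and
\[
w=\exp\bigl(\tfrac\pi2(e-f)\bigr).
\]

\begin{lemma}\label{HR}
The form $\psi(a,b)=\phi(Ca,wb)$ is a Euclidean inner product on $H(Z)_\R$. The adjoint with respect to $\psi$ of a real $\phi$-skew operator $T$ is
\[
T^*=-w^{-1}CTC^{-1}w .
\]
\end{lemma}

\begin{proof}
Let $a,b$ be real primitive classes of degree $d-k$. Then
\[
w\Bigl(\frac{e^jb}{j!}\Bigr)=(-1)^j\frac{e^{k-j}b}{(k-j)!}.
\]
So the summands of the Lefschetz decomposition are mutually orthogonal for $\psi$, and
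\[
\psi(e^ja,e^jb)=\frac{j!}{(k-j)!}\,\phi(Ca,e^kb).
\]
The right side is symmetric and positive definite by the Hodge--Riemann relations. Since $C$ preserves $\phi$, the operator $CTC^{-1}$ is $\phi$-skew. Therefore $\psi(Ta,b)=-\phi(Ca,CTC^{-1}wb)$, which is the stated formula.
\end{proof}

Both $w$ and $C$ normalize $\g(Z)_\R$, the latter because it is a graded ring automorphism. So $\g(Z)_\R$ is closed under adjoints, and hence reductive. Since it is perfect, $\g(Z)$ is semisimple.

\section{Construction of the Markman operator}\label{sec:proof}

Let $X$, $Y$ and $\Phi$ be as in Theorem \ref{main}, with $\dim X=2n$. Use $\Phi^H$ to identify $H(X)$ and $H(Y)$ with one vector space $H$. The form $\phi$, the operators $W$ and $C$, and the algebra $B=B(X)=B(Y)$ are then the same for the two varieties. So is the $\Q$-algebra $\mathcal R\subset\End H$ of algebraic operators.

The gradings and the cup products differ. Write $h$ and $A$ for those of $X$, and $h'$ and $A'$ for those of $Y$. Choose ample line bundles on $X$ and $Y$, and let
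\[
(e,h,f),\qquad (e',h',f')
\]
be their Lefschetz triples. All six operators are rational and $\phi$-skew, and they commute with $W$. Put $\g=\g(X)$ and $G=G(X)$.

\subsection{The Lefschetz triple of $Y$}

\begin{lemma}\label{triple}
The operators $e',h',f'$ lie in $\g$. The eigenvalues of $\ad h'$ on $\g$ lie in $\{-2,0,2\}$.
\end{lemma}

\begin{proof}
The operators $\exp(th')$ commute with $W$ and normalize $B=B(Y)$. The same is true of $\exp(te')$ for $t\in\mathbb Z$, by Theorem \ref{hochschild} applied to tensor products with line bundles on $Y$. By Lemma \ref{rotation}, all these operators normalize $\g_\C=\mathfrak l(B,W)$. Since $\exp(te')$ is polynomial in $t$, differentiation gives $[h',\g]\subset\g$ and $[e',\g]\subset\g$.

All derivations of the semisimple algebra $\g$ are inner. So we can write $h'=h_1+h_2$, where $h_1\in\g$ and $h_2$ commutes with $\g$. The operator $h_2$ is real and $\phi$-skew. It commutes with $e$, $f$ and $W$, hence with $w$ and $C$. Lemma \ref{HR} for $X$ gives $h_2^*=-h_2$. Thus $h_2$ is diagonalizable with purely imaginary eigenvalues.

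On the other hand, $\ad h_1=\ad h'$ is diagonalizable on $\g$ with integer eigenvalues. The weights of a semisimple Lie algebra are rational combinations of its roots, so $h_1$ has rational eigenvalues on $H$. Since $h_1$ commutes with $h'$, the eigenvalues of $h_2=h'-h_1$ are real. Therefore $h_2=0$ and $h'\in\g$. It follows that $2e'=[h',e']\in\g$.

Project $f'$ to $\g$ along a $\g$-stable complement in $\End H$. The projection also completes $(e',h')$ to an $\mathfrak{sl}_2$-triple. By uniqueness it equals $f'$.

For the eigenvalues, conjugate Proposition \ref{structure} by the element $\rho$ of Lemma \ref{rotation}. The eigenspace of $\ad W$ on $\g_\C$ with eigenvalue $2$ is then the corresponding eigenspace of $B$. This is the image $\mathfrak b$ of
\begin{equation}\label{HT2}
\HT^2(Y)=H^2(Y,\mathcal O_Y)\oplus H^1(Y,T_Y)\oplus H^0(Y,\textstyle\bigwedge^2T_Y).
\end{equation}
Since $\g$ is defined over $\Q$ and $\overline W=-W$, we obtain
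\[
\g_\C=\overline{\mathfrak b}\oplus[\mathfrak b,\overline{\mathfrak b}]\oplus\mathfrak b .
\]
On the three summands of \eqref{HT2}, $\ad h'$ acts by $2$, $0$ and $-2$. The same holds on their complex conjugates. So all eigenvalues on $\g_\C$ are even and at most $4$. The eigenspace for $4$ is spanned by brackets between cup products with classes in $H^{0,2}(Y)$ and $H^{2,0}(Y)$, and these brackets vanish. The eigenvalues are symmetric about $0$, because $h'$ belongs to an $\mathfrak{sl}_2$-triple in $\g$. The claim follows.
\end{proof}

\subsection{Comparing the two gradings over $\C$}

Let $\m\subset\g$ be the Lie algebra over $\Q$ generated by $e,f,e',f'$. Let $M\subset G$ be the connected $\Q$-subgroup with Lie algebra $\m$. It commutes with $W$.

\begin{proposition}\label{complexconj}
The Lie algebra $\m$ is semisimple, and $h$ and $h'$ are conjugate under $M(\C)$.
\end{proposition}

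\begin{proof}
Put $J=e-f$ and $J'=e'-f'$. Inside the two copies of $\mathfrak{sl}_2(\C)$, the element $J$ is conjugate to $\ii\,h$ and $J'$ is conjugate to $\ii\,h'$. It is therefore enough to conjugate $J$ to $J'$. By Proposition \ref{structure} and Lemma \ref{triple}, both $\ad J$ and $\ad J'$ are diagonalizable on $\m_\C$, with eigenvalues in $\{0,\pm2\ii\}$.

Elements of $\m_\R$ commute with $C$. So Lemma \ref{HR} for $X$ gives
\[
-T^*=w^{-1}Tw=\exp\bigl(-\tfrac\pi2\ad J\bigr)T,\qquad T\in\m_\R .
\]
Hence $\m_\R$ is closed under adjoints. Being perfect, it is semisimple, and $\theta=\exp(-\frac\pi2\ad J)$ is a Cartan involution of it. The eigenvalues of $\ad J$ show that
\begin{equation}\label{cartan}
\ker\ad J=\ker(\theta-1),\qquad (\ad J)^2=2(\theta-1).
\end{equation}
Lemma \ref{HR} for $Y$ gives the same statements for $J'$ and $\theta'=\exp(-\frac\pi2\ad J')$.

Any two Cartan involutions of $\m_\R$ are conjugate by an inner automorphism \cite[Corollary 6.19]{Kna}. So $J'$ has a conjugate $J''$ under $M(\R)$ which satisfies \eqref{cartan} with the same $\theta$ as $J$. Then $\theta J''=J''$, so $[J,J'']=0$. Also $(\ad J)^2=(\ad J'')^2$, so
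\begin{equation}\label{product}
\ad(J+J'')\circ\ad(J-J'')=0 .
\end{equation}

Let $\mathfrak s$ be a simple ideal of $\m_\C$. Let $a$ and $b$ be the components of $J-J''$ and $J+J''$ in $\mathfrak s$, and suppose that $a\neq0$. Since $\ad a$ is diagonalizable, $\mathfrak s=\ker(\ad a)\oplus[a,\mathfrak s]$, and the first summand normalizes the second. The subalgebra generated by $[a,\mathfrak s]$ is therefore a nonzero ideal, so it is $\mathfrak s$. By \eqref{product}, $b$ commutes with this subalgebra. Hence $b=0$.

We have shown that $J''_{\mathfrak s}=\pm J_{\mathfrak s}$ for each simple ideal $\mathfrak s$, where the subscript denotes the component in $\mathfrak s$. Conjugation by $\exp(\frac{\pi\ii}{2}h_{\mathfrak s})$ changes the sign of $J_{\mathfrak s}=e_{\mathfrak s}-f_{\mathfrak s}$ and fixes the other components. Thus $J$ and $J''$ are conjugate under $M(\C)$.
\end{proof}

\begin{corollary}\label{Ysymp}
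The variety $Y$ is symplectic, and $\g(Y)=\g$.
\end{corollary}

\begin{proof}
Choose $m\in M(\C)$ with $mhm^{-1}=h'$. The cup product $L_{\bar\sigma}$ on $X$ lies in $\g_\C$, and it has eigenvalue $2$ for both $\ad W$ and $\ad h$. So $mL_{\bar\sigma}m^{-1}$ lies in $\mathfrak b$ and has eigenvalue $2$ for $\ad h'$. By \eqref{HT2}, it is the cup product on $Y$ with a class $\tau\in H^2(Y,\mathcal O_Y)$.

Since $L_{\bar\sigma}^n\neq0$, we have $\tau^n\neq0$. Then $\bar\tau$ is a holomorphic $2$-form whose $n$-th power is a nonzero section of the trivial bundle $K_Y$. It is therefore everywhere nondegenerate. Lemma \ref{rotation} now applies to $Y$ and gives $\g(Y)_\C=\mathfrak l(B,W)=\g_\C$, as in \cite{Tae}.
\end{proof}

\subsection{Comparing the two cup products}

\begin{proposition}\label{mult}
If $g\in G(\C)$ satisfies $ghg^{-1}=h'$, then $gAg^{-1}=A'$.
\end{proposition}

\begin{proof}
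Let $\rho$ and $\rho'$ be given by Lemma \ref{rotation} for $X$ and $Y$. Both lie in $G(\C)$ by Corollary \ref{Ysymp}. The first carries the pair $(A,h)$ to $(B,W)$, and the second carries $(A',h')$ to $(B,W)$. So $s=\rho'^{-1}\rho\in G(\C)$ carries $(A,h)$ to $(A',h')$.

The element $s^{-1}g$ lies in $G(\C)$ and commutes with $h$. By Proposition \ref{structure}, it normalizes $A$. Hence $gAg^{-1}=sAs^{-1}=A'$.
\end{proof}

\subsection{Comparing the two gradings by an algebraic cycle}

I need the following standard facts about connected linear algebraic groups in characteristic zero \cite[11.17, 14.22, 20.9]{Bor}.
\begin{enumerate}
\item[(a)] Two conjugate parabolic subgroups which contain a common Borel subgroup are equal.
\item[(b)] If $P$ and $P_1$ are parabolic and $U$ is the unipotent radical of $P$, then $(P\cap P_1)U$ is parabolic.
\item[(c)] Two parabolic $\Q$-subgroups which are conjugate over $\C$ are conjugate by a rational point of the group.
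\end{enumerate}
Fact (c) is the theorem of Borel and Tits, and is usually stated for reductive groups. The general case follows, since parabolic subgroups contain the unipotent radical and there is a Levi decomposition over $\Q$.

\begin{lemma}\label{parabolic}
Let $P,P'\subset M$ be parabolic $\Q$-subgroups which are conjugate over $\C$. Let $K$ be the algebraic subgroup generated by their unipotent radicals $U$ and $U'$. Then $kPk^{-1}=P'$ for some $k\in K(\Q)$.
\end{lemma}

\begin{proof}
The group $K$ is connected and defined over $\Q$. Let $\mathcal Q$ be the projective variety of conjugates of $P$.

The point $P$ is the only fixed point of $U$ on $\mathcal Q$. Indeed, if $P_1$ is fixed, then $U\subset P_1$, because $P_1$ is its own normalizer. By (b), the group $P\cap P_1$ is then parabolic, and (a) gives $P_1=P$. In the same way, $P'$ is the only fixed point of $U'$.

Choose a closed orbit of $K$ on $\mathcal Q$. By Borel's fixed point theorem, it contains a fixed point of $U$ and a fixed point of $U'$. So it contains both $P$ and $P'$. Since the orbit is complete, the stabilizers $K\cap P$ and $K\cap P'$ are parabolic $\Q$-subgroups of $K$, and they are conjugate over $\C$.

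By (c), some $k\in K(\Q)$ conjugates $K\cap P$ to $K\cap P'$. The point $kPk^{-1}$ of $\mathcal Q$ is then fixed by $U'$, so it equals $P'$.
\end{proof}

\begin{proposition}\label{algconj}
There is $g\in M(\Q)$ with $ghg^{-1}=h'$ such that $g$ and $g^{-1}$ are algebraic.
\end{proposition}

\begin{proof}
Let $\mathfrak u$ and $\mathfrak u'$ be the eigenspaces of $\ad h$ and $\ad h'$ on $\m$ with eigenvalue $2$. Let $P$ and $P'$ be the parabolic $\Q$-subgroups of $M$ attached to the cocharacters $t^h$ and $t^{h'}$. Their unipotent radicals are the abelian groups $U=\exp\mathfrak u$ and $U'=\exp\mathfrak u'$. The centralizers of $h$ and $h'$ are Levi subgroups of them.

By Proposition \ref{structure}, each element of $\mathfrak u$ is the cup product with a class $\xi\in H^2(X,\Q)$. This operator commutes with $W$, so $\xi$ has type $(1,1)$. By the Lefschetz $(1,1)$-theorem, $\mathfrak u\subset\mathcal R$. Corollary \ref{Ysymp} allows the same argument on $Y$, so $\mathfrak u'\subset\mathcal R$.

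The units of the finite-dimensional algebra $\mathcal R$ form a closed $\Q$-subgroup of $\mathrm{GL}(H)$. It contains $U$ and $U'$, and hence the group $K$ which they generate. Thus every element of $K(\Q)$ is algebraic.

By Proposition \ref{complexconj}, there is $m\in M(\C)$ with $mhm^{-1}=h'$, and then $mPm^{-1}=P'$. Lemma \ref{parabolic} gives $k\in K(\Q)$ with $kPk^{-1}=P'$. The element $km^{-1}$ normalizes $P'$, so it lies in $P'(\C)$. The orbit of $h'$ under $P'(\C)$ is $h'+\mathfrak u'_\C$. Therefore
\[
khk^{-1}=h'+u
\]
for some $u\in\mathfrak u'_\C$, and $u$ is rational because the other two terms are.

Put $g=\exp(u/2)\,k\in K(\Q)$. Since $[u,h']=-2u$, we get $ghg^{-1}=h'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The variety $Y$ is symplectic by Corollary \ref{Ysymp}. Let $g$ be as in Proposition \ref{algconj}. It maps $H^i(X,\Q)$ onto $H^i(Y,\Q)$ for every $i$. In particular $g(1_X)=r\,1_Y$ for some $r\in\Q^\times$. Put $\gamma=r^{-1}g$. This is $r^{-1}\Phi^H\circ g$ once the identification of $H(X)$ with $H(Y)$ is undone.

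Let $x\in H^*(X,\Q)$. By Proposition \ref{mult}, $\gamma L_x\gamma^{-1}$ is the cup product with some class on $Y$. Applying this operator to $1_Y=\gamma(1_X)$ shows that the class is $\gamma(x)$. Hence $\gamma(xz)=\gamma(x)\gamma(z)$ for all $z$, which proves (i).

The maps $\gamma$ and $\gamma^{-1}$ are algebraic by Proposition \ref{algconj}. A cycle of dimension $2n-j$ shifts degrees by $2j$. Since $\gamma$ and $\gamma^{-1}$ preserve degrees, the components with $j\neq0$ act by zero and can be discarded. This proves (ii).

Finally, $g$ preserves $\phi$, so
\[
\int_Xx=\phi(1_X,x)=\phi(g1_X,gx)=r^2\int_Y\gamma(x).
\]
This proves (iii).
\end{proof}

\section{Chow motives, fields of definition and canonical covers}\label{sec:app}

\subsection{Chow motives}

\begin{corollary}\label{chow}
Let $X$ be a symplectic variety whose Chow motive $\mathfrak h(X)$ is finite-dimensional in the sense of Kimura. If $D^b(X)\cong D^b(Y)$, then $\mathfrak h(X)\cong\mathfrak h(Y)$ as rational Chow motives.
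\end{corollary}

\begin{proof}
The components of the Mukai vectors of the kernels of $\Phi$ and $\Phi^{-1}$ exhibit $\mathfrak h(Y)$ as a direct summand of a finite sum of Tate twists of $\mathfrak h(X)$, as in \cite{Orl}. So $\mathfrak h(Y)$ is finite-dimensional.

The cycles in Theorem \ref{main}(ii) give morphisms between $\mathfrak h(X)$ and $\mathfrak h(Y)$ in both directions. Each composition differs from the identity by a homologically trivial endomorphism. Such an endomorphism is nilpotent \cite[Proposition 7.5]{Kim}, so both compositions are invertible.
\end{proof}

For example, the generalized Kummer varieties of an abelian surface have finite-dimensional motives \cite{FTV}. So Conjecture \ref{conj}(i) holds for them and all their Fourier--Mukai partners.

\subsection{Fields of definition}

\begin{corollary}\label{galois}
Let $X$ and $Y$ be smooth, projective and geometrically connected over a subfield $F\subset\C$. Suppose that $X_\C$ is symplectic and that there is an $F$-linear exact equivalence $D^b(X)\cong D^b(Y)$. Then the cycles in Theorem \ref{main} can be chosen over $F$. In particular, for every prime $\ell$ there is a Galois equivariant isomorphism of graded rings
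\[
H^*_{\mathrm{\acute et}}(X_{\overline F},\Q_\ell)\cong H^*_{\mathrm{\acute et}}(Y_{\overline F},\Q_\ell).
\]
\end{corollary}

\begin{proof}
The kernels of the equivalence and of its inverse are defined over $F$. Choose the ample line bundles of Section \ref{sec:proof} over $F$. The Galois group acts on
\[
H^{\mathrm{even}}\otimes\Q_\ell\cong\bigoplus_jH^{2j}_{\mathrm{\acute et}}(X_{\overline F},\Q_\ell(j)),
\]
and $\Phi^H$ identifies this action with the one coming from $Y$. The action commutes with $e,h,e',h'$. By uniqueness it commutes with $f$ and $f'$, and hence with $\m$.

Let $L_\xi\in\mathfrak u$. Then $\xi=L_\xi(1_X)$ is a Galois invariant element of $\mathrm{NS}(X_\C)_\Q=\mathrm{NS}(X_{\overline F})_\Q$. Averaging a representing divisor over its conjugates shows that $\xi$ is the class of a $\Q$-divisor defined over $F$. The same holds for $\mathfrak u'$ on $Y$. The proof of Proposition \ref{algconj} now works with $\mathcal R$ replaced by the algebra of operators induced by cycles over $F$.
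\end{proof}

When $F$ is a number field, it follows that $X$ and $Y$ have the same $L$-function in each cohomological degree.

\subsection{Canonical covers}

The last corollary applies, for example, to Enriques manifolds whose canonical cover is hyperk\"ahler.

\begin{corollary}\label{covers}
Let $X$ be a variety with torsion canonical bundle whose canonical cover is symplectic. If $D^b(X)\cong D^b(Y)$, then the homological motives of $X$ and $Y$ are isomorphic as algebra objects.
\end{corollary}

\begin{proof}
The canonical bundles of $X$ and $Y$ have the same order. By Bridgeland--Maciocia \cite{BM}, the equivalence lifts to an equivalence $\widetilde\Phi$ of the canonical covers $\widetilde X$ and $\widetilde Y$. This lift intertwines the actions of the two deck groups, for some isomorphism between these groups.

Apply Section \ref{sec:proof} to $\widetilde\Phi$, with ample line bundles pulled back from $X$ and $Y$. The two deck groups have the same image in $\mathrm{GL}(H)$. This image commutes with both Lefschetz triples, hence with $M$. So the Markman operator restricts to a ring isomorphism between the invariant subrings, which are $H^*(X,\Q)$ and $H^*(Y,\Q)$. Composing with the pullbacks and pushforwards along the two covers shows that this isomorphism and its inverse are induced by algebraic cycles.
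\end{proof}

\end{document}
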